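\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\def\R{{\mathbb R}}
\def\SNO{\omega_{N-1}}
\def\Krad{K^{\rm rad}_{N,p}}
\def\Hn{{\mathcal H}^{n}}
\def\T{{\mathcal T}}

\title{The best constant in the embedding of $W^{2,p}(\R^N)$ into $L^{Np/(N-2p)}(\R^N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the best constant in the Sobolev inequality $\|u\|_{Np/(N-2p)}\le C\|\nabla^2u\|_p$, with the Euclidean norm of the full Hessian, is the best constant for radial functions, when $p=1$ and when $2\le p<N/2$. In the latter range the optimizer is radial and unique up to the symmetries of the problem. For the embedding into the Lorentz space we compute the best constant explicitly for all $1<p<N/2$. The main tool is a symmetrization for the Hessian, built from a family of obstacle problems.
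\end{abstract}

\section{Introduction}
Let $N\ge3$ and $1\le p<N/2$. Throughout the paper we write
\[
 q=\frac{Np}{N-2p},\qquad k=\frac Nq=\frac Np-2,\qquad n=N-1 .
\]
The Sobolev inequality of second order states that
\begin{equation}\label{eq:sob}
 \|u\|_q\le C\,\|\nabla^2u\|_p,\quad\forall u\in \dot W^{2,p}(\R^N),\qquad\text{where }|\nabla^2u|^2=\sum_{i,j=1}^N\Big(\frac{\partial^2u}{\partial x_i\partial x_j}\Big)^2 .
\end{equation}
Here $\dot W^{2,p}(\R^N)$ is the completion of the real valued $C_c^\infty$ functions in the norm $\|\nabla^2u\|_p$. We denote the smallest admissible $C$ by $K_{N,p}$.

For first derivatives the best constants are due to Federer--Fleming and Maz'ya when $p=1$, and to Aubin \cite{au} and Talenti \cite{ta} when $p>1$. For the full gradient $\nabla^mu$ of higher order they are known in the limiting case $mp=N$. Shafrir \cite{sh}, extending a result of Humbert and Nazaret for $N\le2$, found the norm of the embedding of $\dot W^{N,1}$ into $L^\infty$, and Shafrir and Spector \cite{ss} found the sharp exponential inequalities. These proofs estimate $u$ at a single point by means of a fundamental solution. When $mp<N$ such estimates lose the constant, and one needs a symmetrization. The Schwarz symmetrization $u^*$ does not preserve $\dot W^{2,p}$; a second order substitute, suited to finding optimal target spaces, is studied by Cianchi \cite{ci}. If $\nabla^2u$ is replaced by $\Delta u$, the problem reduces to radial functions by the work of Lieb \cite{lieb} and Lions \cite{lions}. This gives $K_{N,2}$, because $\|\nabla^2u\|_2=\|\Delta u\|_2$. To our knowledge, $p=2$ is the only case of \eqref{eq:sob} that has been settled in the literature.

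For radial functions \eqref{eq:sob} is a problem in one variable. Its best constant is (see Section~\ref{sec:prel}; $\SNO$ is the area of ${\mathbb S}^{N-1}$)
\begin{equation}\label{eq:Krad}
 \Krad=\SNO^{-2/N}\sup_{0\ne w\in W^{1,p}(\R)}\frac{\|\T w\|_{L^q(\R)}}{\big\|\sqrt{((k+1)w-w')^2+nw^2}\,\big\|_{L^p(\R)}},
\end{equation}
where $\T w(t)=\int_t^\infty e^{-k(y-t)}w(y)\,dy$. We prove the following theorem.

\begin{theorem}\label{th:main}
(i) If $p=1$ or $2\le p<N/2$, then $K_{N,p}=\Krad$.\\
(ii) Let $2\le p<N/2$. There is exactly one positive $U\in\dot W^{2,p}(\R^N)$ which is a convex function of $|x|^2$ and a weak solution of
\begin{equation}\label{eq:PDE}
 \sum_{i,j=1}^N\frac{\partial^2}{\partial x_i\partial x_j}\Big(|\nabla^2U|^{p-2}\frac{\partial^2U}{\partial x_i\partial x_j}\Big)=U^{q-1},\qquad U(0)=1 .
\end{equation}
We have $K_{N,p}=\|U\|_q^{1-q/p}$, and $\|u\|_q=K_{N,p}\|\nabla^2u\|_p$ if and only if $u(x)=c\,U(\lambda(x-x_0))$ for some $c\in\R$, $\lambda>0$ and $x_0\in\R^N$.
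\end{theorem}

\begin{remark}
By scaling, $K_{N,p}$ is also the best constant in $W^{2,p}_0(\Omega)$ for every nonempty open set $\Omega\subset\R^N$.
\end{remark}

\begin{remark}
Theorem~\ref{th:main} leaves open the range $1<p<2$, and the description of the optimizers for $p=1$. We know no closed formula for $\Krad$ when $p\neq2$.
\end{remark}

If $L^q$ is replaced by the smaller Lorentz space $L^{q,p}$, we can treat all $p>1$, and the constant is explicit. The corresponding first order result is due to Alvino \cite{al}.

\begin{theorem}\label{th:lor}
For $1<p<N/2$ and $u\in\dot W^{2,p}(\R^N)$,
\begin{equation}\label{eq:lor}
 \Big(\frac Np-2\Big)\sqrt{\Big(\frac Np-1\Big)^2+N-1}\;\Big(\int_{\R^N}\frac{u^*(x)^p}{|x|^{2p}}\,dx\Big)^{1/p}\le\|\nabla^2u\|_p ,
\end{equation}
and the constant cannot be increased.
\end{theorem}

The main ingredient for $p\ge2$ is a P\'olya--Szeg\H{o} principle for the Hessian (Proposition~\ref{prop:sym}). To every $u$ it associates a radial function $v$ such that
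\[
 \int_{B_r}u^*\le\int_{B_r}v\quad\text{and}\quad\int_{B_r}|\nabla^2v|^2\le\int_{B_r}\big(|\nabla^2u|^*\big)^2,\qquad\forall r>0 .
\]
Schwarz symmetrization writes $|u|$ as an integral of characteristic functions and replaces each set by a ball. In effect, we write the Newtonian potential of $|\Delta u|$ as an integral of \emph{torsion functions} of nested sets, and replace these sets by balls.

The nested sets come from a classical obstacle problem, see \cite{bbc} and, under the name of partial balayage, \cite{gs}. The integral representation is the Baiocchi transformation familiar from Hele-Shaw flow. Ouyang, Spector and Stockdale \cite{oss} recently used obstacle problems to prove a dimension-free weak type bound for Riesz transforms, and \cite{bs} contains such bounds for the Hessian. Our estimate \eqref{eq:Qt} was suggested by \v{S}ver\'ak's quasiconvex functions on symmetric matrices \cite{sv}; see also Guerra \cite{gu}.

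For $p=1$ the proof is different. It combines the Minkowski inequality of Agostiniani, Fogagnolo and Mazzieri \cite{afm} for the sets $\{|u|>t\}$ with the isoperimetric inequality for the sets $\{|u|>t\}\cup\{|\nabla u|>\lambda\}$.

\section{Preliminaries}\label{sec:prel}
We identify a radial function with a function of $r=|x|$. For a radial $U$ put
\[
 s=-U'/r,\qquad a=U''=-(rs)',\qquad\text{so that}\quad|\nabla^2U|^2=a^2+ns^2,\quad-\Delta U=ns-a .
\]
If $s=r^{-N/p}w(\log r)$, then $U=r^{-k}(\T w)(\log r)$ and $a=r^{-N/p}((k+1)w-w')(\log r)$. The radial elements of $\dot W^{2,p}$ correspond in this way to $w\in W^{1,p}(\R)$, that is, to $s,rs'\in L^p(\R^N)$. This gives \eqref{eq:Krad}. The bound $k\|\T w\|_p\le\|w\|_p$ is Hardy's inequality
\begin{equation}\label{eq:hardy}
 k\,\|U/r^2\|_p\le\|s\|_p .
\end{equation}

We denote by $X^*$ the symmetric decreasing rearrangement of $|X|$. For nonnegative radial functions we write $X\prec Y$ if $\int_{B_r}X\le\int_{B_r}Y$ for all $r$. In that case
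\begin{equation}\label{eq:prec}
 \int\zeta X\le\int\zeta Y\quad\text{for every radial nonincreasing }\zeta\ge0 .
\end{equation}
Taking $\zeta=(u^*)^{q-1}$ and using H\"older's inequality, we see that for $u,v\in L^q$ the relation $u^*\prec v$ implies $\|u\|_q\le\|v\|_q$, with equality only if $u^*=v$.

Let $(E_r)_{r>0}$ be an increasing family of sets with $|E_r|=|B_r|$, and let $X$ be integrable on each of them. Then $r\mapsto\int_{E_r}X$ is locally absolutely continuous, and we define the radial function $\langle X\rangle$ by
\[
 \int_{B_r}\langle X\rangle=\int_{E_r}X,\qquad\forall r>0 .
\]
It is a limit of averages of $X$. Hence Jensen's inequality $\Phi(\langle X\rangle)\le\langle\Phi(X)\rangle$ holds a.e.\ for convex $\Phi$, also when $X$ is vector valued.

We shall use the following known results.
\begin{itemize}
\item[(A)] (Talenti \cite{ta2}.) If $0\le w\in H^2(\R^N)$, $|\{w>0\}|\le|B_R|$, and $-\Delta w\le c$ on $\{w>0\}$ with $c>0$, then $w^*\le\frac c{2N}(R^2-|x|^2)_+$.
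\item[(B)] (Brothers--Ziemer \cite{bz}.) Let $0\le w\in H^1(\R^N)$ with $|\{w>0\}|<\infty$. If $\|\nabla w\|_2=\|\nabla w^*\|_2$ and $\nabla w^*\ne0$ a.e.\ on $\{w^*>0\}$, then $w$ is a translate of $w^*$.
\item[(C)] (Lions \cite[Theorem I.1]{lions}.) For $1<p<N/2$ the constant $K_{N,p}$ is attained in $\dot W^{2,p}$.
\item[(D)] (Agostiniani--Fogagnolo--Mazzieri \cite{afm}.) If $E\subset\R^N$ is a bounded open set with smooth boundary and $|E|=|B_r|$, then $\int_{\partial E}|H|\ge n\,\SNO r^{N-2}$, where $H$ is the sum of the principal curvatures.
\end{itemize}

Let $I_2=(-\Delta)^{-1}$ be the Newtonian potential; it maps $L^p$ onto $\dot W^{2,p}$ for $1<p<N/2$. For a symmetric matrix $M$ set
\begin{equation}\label{eq:Q}
 Q(M)=|M|^2-(\operatorname{tr}M)^2,\qquad\text{so that}\quad Q(M)\ge-\frac nN(\operatorname{tr}M)^2 .
\end{equation}
In the next lemma, and in its applications, relations between sets hold up to null sets.

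\begin{lemma}\label{lem:obs}
Let $2\le p<N/2$, $u\in\dot W^{2,p}$ and $F=-\Delta u$. There are functions $0\le\varphi_t\in L^1\cap H^2$, $t>0$, nonincreasing in $t$, such that the sets $\Omega_t=\{\varphi_t>0\}$ satisfy $|\Omega_t|\le(\|F\|_p/t)^p$ and
\begin{gather}
 -\Delta\varphi_t=(|F|-t)1_{\Omega_t},\qquad|F|\le t\text{ outside }\Omega_t,\qquad\int_{\Omega_t}|F|=t|\Omega_t|,\label{eq:bal}\\
 \int_{\Omega_t}Q(\nabla^2u)\ge-\frac nN\,t^2|\Omega_t| .\label{eq:Qt}
\end{gather}
\end{lemma}

\begin{proof}
For $h\in L^p$ let $\varphi_t[h]$ be the minimizer of
\[
 \int_{\R^N}\tfrac12|\nabla\varphi|^2+t|\varphi|-h\varphi,\qquad\varphi\in L^1\cap H^1 .
\]
It exists by the direct method, because $h$ is the sum of a function bounded by $t/2$ and a function in $L^1\cap L^2$, and it is unique. It satisfies
\[
 -\Delta\varphi=h-t\sigma,\qquad|\sigma|\le1,\qquad\sigma\varphi=|\varphi| ,
\]
with test functions in $L^1\cap H^1$. In particular $\varphi\in H^2_{\rm loc}$, and its first and second derivatives vanish a.e.\ on $\{\varphi=0\}$.

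Test the difference of two such equations with the positive part of the difference of the solutions. This shows that $\varphi_t[h]$ is nondecreasing in $h$, and nonincreasing in $t$ when $h\ge0$. It is also odd in $h$. Thus $\varphi_t:=\varphi_t[|F|]$ and $\psi:=\varphi_t[F]$ satisfy
\begin{equation}\label{eq:psi}
 |\psi|\le\varphi_t,\qquad|\Delta(u-\psi)|\le t .
\end{equation}
Testing the equation of $\varphi_t$ with $\eta=\min(\varphi_t/\varepsilon,1)$ gives $t\int\eta\le\|F\|_p(\int\eta)^{1/p'}$, and the bound on $|\Omega_t|$ follows. The first two statements in \eqref{eq:bal} follow from the equation. The third one holds because $\varphi_t,\Delta\varphi_t\in L^1$, so that $\int\Delta\varphi_t=0$.

Both $\Delta\varphi_t$ and $\Delta\psi$ vanish outside $\Omega_t$, so they lie in $L^2$, and $\varphi_t,\psi\in H^2$. Since $\nabla^2\psi$ vanishes outside $\Omega_t$, it lies in $L^{p'}$ as well. Integration by parts and density give $\int Q(\nabla^2\psi)=0$ and $\int\nabla^2u\cdot\nabla^2\psi=\int\Delta u\,\Delta\psi$. Hence
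\[
 \int_{\Omega_t}Q(\nabla^2u)=\int_{\Omega_t}Q(\nabla^2(u-\psi)),
\]
and \eqref{eq:Qt} follows from \eqref{eq:Q} and \eqref{eq:psi}.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}
The proof has four parts. We construct the symmetrization, use it to find $K_{N,p}$ for $p\ge2$, and then identify the optimizers. The last part treats $p=1$ and is independent of the others.

\subsection{A symmetrization for the Hessian}

\begin{proposition}\label{prop:sym}
Let $2\le p<N/2$ and $0\neq u\in\dot W^{2,p}$. There is a positive $v\in\dot W^{2,p}$, which is a convex and strictly decreasing function of $|x|^2$, such that
\begin{equation}\label{eq:sym}
 u^*\prec v\qquad\text{and}\qquad|\nabla^2v|^2\prec\big(|\nabla^2u|^*\big)^2 .
\end{equation}
If $\|u\|_q=\|v\|_q$, then $u=\pm v(\cdot-x_0)$ for some $x_0\in\R^N$.
\end{proposition}

\begin{proof}
We use the notation of Lemma~\ref{lem:obs}. Define $R_t$ by $|B_{R_t}|=|\Omega_t|$, and put
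\begin{equation}\label{eq:v}
 v_t(x)=\frac1{2N}\int_t^\infty(R_\lambda^2-|x|^2)_+\,d\lambda,\qquad v=v_0 .
\end{equation}
Since $R_t\le Ct^{-p/N}$, the function $v$ is finite for $x\ne0$ and tends to zero at infinity. It is convex in $|x|^2$, and
\[
 -v'(r)/r=\tau(r)/N,\qquad\text{where }\tau(r)=\sup\{t:R_t>r\}\quad(\sup\emptyset=0).
\]

\emph{Step 1: the Hessian.} Fix $r>0$ and write $\tau=\tau(r)$. Let $\Omega^-=\bigcup_{t>\tau}\Omega_t$ and $\Omega^+=\bigcap_{t<\tau}\Omega_t$, with $t$ rational. Then $|\Omega^-|\le|B_r|\le|\Omega^+|$. Passing to the limit in Lemma~\ref{lem:obs} we get
\[
 |F|\le\tau\text{ outside }\Omega^-,\qquad\int_{\Omega^-}|F|=\tau|\Omega^-|,\qquad\int_{\Omega^-}Q(\nabla^2u)\ge-\frac nN\tau^2|\Omega^-| .
\]
As $F\ne0$, it follows that $\tau>0$. We then also have $\int_{\Omega^+}|F|=\tau|\Omega^+|<\infty$, so $|F|=\tau$ on $\Omega^+\setminus\Omega^-$. Using \eqref{eq:Q} on this set, we find that every $E_r$ with $\Omega^-\subset E_r\subset\Omega^+$ and $|E_r|=|B_r|$ satisfies
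\begin{equation}\label{eq:Er}
 \int_{E_r}|F|=\tau(r)|B_r|,\qquad\int_{E_r}Q(\nabla^2u)\ge-\frac nN\tau(r)^2|B_r| .
\end{equation}
Choose these sets increasing in $r$. The first identity says that $v$ and $I_2\langle|F|\rangle$ have the same derivative. By Jensen's inequality $\langle|F|\rangle\in L^p$. Hence $v=I_2\langle|F|\rangle\in\dot W^{2,p}$ and $(\Delta v)^2\le\langle F^2\rangle$.

With $s=\tau/N$ we have $Q(\nabla^2v)=-nr^{-n}(r^Ns^2)'$. Moreover $r^Ns^2\to0$ as $r\to0$, since $\tau^2|B_r|\le\int_{E_r}F^2$. Therefore, by \eqref{eq:Er},
\[
 \int_{B_r}|\nabla^2v|^2=\int_{B_r}(\Delta v)^2-\frac nN\tau^2|B_r|\le\int_{E_r}\big(F^2+Q(\nabla^2u)\big)=\int_{E_r}|\nabla^2u|^2 .
\]
This proves the second relation in \eqref{eq:sym}.

\emph{Step 2: the function.} For $0<t<t'$ the function $\varphi_t-\varphi_{t'}$ is nonnegative and vanishes outside $\Omega_t$. By \eqref{eq:bal}, $-\Delta(\varphi_t-\varphi_{t'})\le t'-t$. So (A) gives
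\[
 (\varphi_t-\varphi_{t'})^*\le\frac{t'-t}{2N}(R_t^2-|x|^2)_+ .
\]
Summing over finer and finer partitions of $[t,t']$, we obtain
\begin{equation}\label{eq:conc}
 \int_E(\varphi_t-\varphi_{t'})\le\int_{B_r}(v_t-v_{t'})\qquad\text{whenever }|E|=|B_r| .
\end{equation}
The functions $(|F|-t)1_{\Omega_t}$ are bounded in $L^p$. They converge a.e.\ to $0$ as $t\to\infty$ and to $|F|$ as $t\to0$. Hence $\varphi_t$ converges weakly in $L^q$ to $\varphi_\infty:=0$ and to $\varphi_0:=I_2|F|$, respectively, and \eqref{eq:conc} holds for $0\le t<t'\le\infty$. Since $|u|\le\varphi_0$, we conclude that $u^*\le\varphi_0^*\prec v$.

\emph{Step 3: equality.} Suppose $\|u\|_q=\|v\|_q$. Then $\varphi_0^*=v$ and $|I_2F|=I_2|F|$. Thus $F$ has one sign and $u=\pm\varphi_0$. The sets $E_r'=\{\varphi_0>v(r)\}$ have measure $|B_r|$ and exhaust $\R^N$. For $E=E_r'$, equality holds in \eqref{eq:conc} for the interval $(0,\infty)$, hence for both $(0,t)$ and $(t,\infty)$. So $\int_{E'_r}\varphi_t=\int_{B_r}v_t$ for all $r$ and $t$. The right hand side is constant for $r\ge R_t$, and therefore $\Omega_t=E'_{R_t}$.

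It follows that \eqref{eq:Er} applies to $E_r'$, that is, $\int_{E'_r}(-\Delta\varphi_0)=\int_{B_r}(-\Delta v)$. For every $\lambda>0$ the layer cake formula now gives
\[
 \int|\nabla(\varphi_0-\lambda)_+|^2=\int(-\Delta\varphi_0)(\varphi_0-\lambda)_+=\int(-\Delta v)(v-\lambda)_+=\int|\nabla(v-\lambda)_+|^2 .
\]
Since $v'<0$, (B) shows that $\varphi_0$ is a translate of $v$.
\end{proof}

\subsection{The value of $K_{N,p}$ for $p\ge2$}
The function $|\nabla^2v|$ need not be monotone, so \eqref{eq:sym} does not directly bound $\|\nabla^2v\|_p$. We argue by duality, and for this we need a monotonicity property of a radial equation.

For a radial $f$ put $\bar f(r)=r^{-N}\int_0^rf(\varrho)\varrho^n\,d\varrho=\int_0^1f(\lambda r)\lambda^n\,d\lambda$. If $f\in L^{q'}$ and $U\in\dot W^{2,p}$ is radial, then
\begin{equation}\label{eq:fU}
 \int_{\R^N}fU=\int_{\R^N}r^2\bar f\,s,\qquad s=-U'/r .
\end{equation}
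Given $s$, we write
\[
 a=-(rs)',\qquad m=\sqrt{a^2+ns^2},\qquad\alpha=m^{p-2}a,\qquad\beta=m^{p-2}s .
\]

\begin{proposition}\label{prop:mono}
Let $2\le p<N/2$. Let $f\ge0$, $f\neq0$, be bounded and supported in $B_R$, and assume that $f^{1/(q-1)}$ is a convex function of $|x|^2$. Let $s$ be the unique minimizer of
\begin{equation}\label{eq:func}
 \int_{B_R}\Big(\frac{m^p}p-r^2\bar f\,s\Big)\,dx
\end{equation}
among radial functions with $s,rs'\in L^p(B_R)$. Then $m$ is decreasing on $(0,R]$.
\end{proposition}

\begin{proof}
A dot denotes $r\,d/dr$. The Euler--Lagrange equation is
\begin{equation}\label{eq:ode}
 \dot\alpha+n(\alpha+\beta)=r^2\bar f ,
\end{equation}
with the natural boundary condition $\alpha(R)=0$. Note that $\bar f$ is positive, nonincreasing and $C^1$ on $(0,\infty)$. Since $a$ is a continuous function of $(\alpha,s)$, both $\alpha$ and $s$ are $C^1$ on $(0,R]$.

\emph{Step 1: $s$ is positive and nonincreasing.} Comparison with $|s|$ gives $s\ge0$. If $s$ fails to be nonincreasing, there are $t>0$ and an interval $(r_1,r_2)$ on which $s<t$, with $s(r_2)=t$ and either $s(r_1)=t$ or $r_1=0$. The mean of $ns-a=r^{-n}(r^Ns)'$ over $\{r_1<|x|<r_2\}$ is then $Nt$. As $\sqrt N\,m\ge ns-a$, the mean of $m^p$ is at least $(\sqrt N\,t)^p$. So replacing $s$ by $t$ on $(r_1,r_2)$ strictly decreases \eqref{eq:func}, which is impossible.

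If $s(R)=0$, then \eqref{eq:ode} gives $\dot\alpha(R)>0$. Hence $(rs)'>0$ just to the left of $R$, contradicting $s\ge0$. Thus $s\ge s(R)>0$. Consequently $a$ is a smooth function of $(\alpha,s)$, and $\alpha,s,a,m$ are $C^2$ on $(0,R]$.

Since $\alpha\in L^{p'}(B_R)$ and $np'\ge N$, we have $\liminf_{r\to0}r^n|\alpha|=0$. By \eqref{eq:ode}, $(r^n\alpha)'\le r^N\bar f$, and $r^N\bar f$ is nondecreasing. Therefore
\begin{equation}\label{eq:alpha}
 \alpha\le r^2\bar f .
\end{equation}

\emph{Step 2: an estimate from the origin outwards.} Put
\[
 \gamma=\frac as,\qquad c=\gamma+1=-\frac{\dot s}s\ge0,\qquad\xi=\frac{r^2\bar f}\beta>0,\qquad\varepsilon=-\frac{r\bar f'}{\bar f}\ge0,\qquad\mu=-\frac{\dot m}m .
\]
Our aim is $\mu>0$. We have $\dot\beta/\beta=-c-(p-2)\mu$. From \eqref{eq:ode} and $m^2=s^2(\gamma^2+n)$ we get
\begin{equation}\label{eq:sys}
 \dot\gamma=\xi-nc+\gamma c+(p-2)\gamma\mu,\qquad\frac{\dot\xi}\xi=2-\varepsilon+c+(p-2)\mu,\qquad\mu=c-\frac{\gamma\dot\gamma}{\gamma^2+n} .
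\end{equation}
Eliminating $\dot\gamma$ gives
\begin{equation}\label{eq:mu}
 \mu=\frac{nc^2-\gamma\xi}{n+(p-1)\gamma^2} .
\end{equation}
The function $\chi=c/\xi\ge0$ satisfies
\[
 \dot\chi=1-(N+2-\varepsilon)\chi-(p-2)\frac\mu\xi,\qquad\frac\mu\xi=\frac{1-c(1-n\chi)}{n+(p-1)\gamma^2} .
\]
Let $\chi_0=\frac{N+1-p}{n(N+2)}$, so that $\frac1{2n}<\chi_0<\frac1n$. Where $\chi<\chi_0$ we have $\mu/\xi\le1/n$, and hence $\dot\chi\ge(N+2)(\chi_0-\chi)$. If $\chi<\chi_0$ at some point, this would force $\chi\to-\infty$ as $r\to0$. So $\chi\ge\chi_0$ on $(0,R]$.

By \eqref{eq:mu}, $\mu\le0$ implies $\gamma/(\gamma+1)\ge n\chi_0$. In other words,
\begin{equation}\label{eq:g0}
 \mu\le0\quad\Longrightarrow\quad\gamma\ge\gamma_0:=\frac{N+1-p}{p+1}>1 .
\end{equation}
In particular $\mu(R)>0$. By \eqref{eq:alpha} and $\beta\ge s(R)^{p-1}$ we also have
\begin{equation}\label{eq:near0}
 \mu(r)>0\qquad\text{if}\quad r^2\|f\|_\infty\le s(R)^{p-1} .
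\end{equation}

\emph{Step 3: if $(p-2)\mu\ge0$ on $(0,R]$, then $\mu>0$ on $(0,R]$.} Let $J(r)=\int_r^\infty\varrho\bar f(\varrho)\,d\varrho$ and $L=n\beta-\alpha-J$. By \eqref{eq:ode}, $\dot L=-n(p-2)\mu\beta\le0$. At $r=R$ we have $c=1$, so $\xi\le2n$, and $J=\xi\beta/(N-2)$ because $\bar f$ is a multiple of $r^{-N}$ for $r\geq R$. Thus $L(R)\ge0$, and
\begin{equation}\label{eq:J}
 J\le(n-\gamma)\beta\quad\text{on }(0,R] .
\end{equation}
Suppose that $\mu$ has a first zero $r_1$. At this point $\gamma\ge\gamma_0>1$, $\xi=nc^2/\gamma$ and $\dot\gamma=c(\gamma^2+n)/\gamma$. Since $\gamma\xi/c^2<n$ to the left of $r_1$, \eqref{eq:sys} gives at $r_1$
\[
 0\le\frac{\dot\gamma}\gamma+\frac{\dot\xi}\xi-\frac{2\dot\gamma}c=4-\varepsilon-\frac{n(\gamma-1)}{\gamma^2} .
\]
Hence $\varepsilon(r_1)\le4$. By Minkowski's integral inequality $\bar f^{1/(q-1)}$ is convex in $r^2$, so it lies above its tangent:
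\[
 \bar f(r)\ge\bar f(r_1)\Big(1-\frac2{q-1}\Big(\frac{r^2}{r_1^2}-1\Big)\Big)_+^{q-1},\qquad r\ge r_1 .
\]
Integrating, we find $J\ge\frac{q-1}{4q}\,\xi\beta$ at $r_1$. Together with \eqref{eq:J} this shows that $\gamma<n$ and
\[
 1-\frac1q\le\Theta(\gamma)\le\Theta(\gamma_0),\qquad\text{where }\Theta(\gamma)=\Big(1-\frac\gamma n\Big)\frac{4\gamma}{(\gamma+1)^2} .
\]
We used that $\Theta$ decreases on $[1,n]$.

We claim that in fact $\Theta(\gamma_0)<1-1/q$. If $N\le p^2+3p$, then $\gamma_0/N\ge1/q$ and the claim is clear. If $N>p^2+3p$, then $N(p-1)>2p^2$, that is, $p^2>q$. Using $N(N+1-p)\le(N+2)(N-p)$ and $N^2\le n(N+2)$, we get
\[
 \Theta(\gamma_0)=\frac{4(Np-2)(N+1-p)}{n(N+2)^2}\le\frac{4p(N-p)}{N^2}=1-\frac{p^2}{q^2}<1-\frac1q .
\]
This contradiction completes Step 3.

\emph{Step 4: continuity in the exponent.} Keep $f$ and $R$ fixed, and let the exponent in \eqref{eq:func} range over $[2,p]$. Since $q$ increases with the exponent, the hypothesis on $f$ holds throughout, and so do Steps 1--3.

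The pair $(\alpha,s)$ depends continuously on the exponent, locally uniformly on $(0,R]$. Indeed, the energies are uniformly bounded, so by \eqref{eq:ode} these pairs are bounded in $W^{1,p'}_{\rm loc}(0,R]$. Any limit is a solution of \eqref{eq:ode} with finite energy and $\alpha(R)=0$. It is the minimizer, by convexity and because functions vanishing near $0$ are dense in the energy space.

By \eqref{eq:mu} and \eqref{eq:near0}, the set of exponents for which $\mu>0$ on $(0,R]$ is therefore open in $[2,p]$. By Step 3 it is closed and contains $2$. Hence it contains $p$.
\end{proof}

\begin{proof}[Proof of part (i) of Theorem~\ref{th:main} for $p\ge2$]
Let $u$ and $v$ be as in Proposition~\ref{prop:sym}. With the notation \eqref{eq:v}, the function $f=(v_{1/j}-v_j)^{q-1}$ satisfies the hypotheses of Proposition~\ref{prop:mono} if $j$, and then $R$, are large. Let $s$ be the corresponding minimizer, and extend $m$ by zero outside $B_R$. We test the Euler--Lagrange equation with $s_v=-v'/r$. Then we use \eqref{eq:sym} and \eqref{eq:prec} with the nonincreasing weight $m^{p-2}1_{B_R}$, followed by H\"older's inequality:
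\begin{equation}\label{eq:test}
 \int_{B_R}r^2\bar f\,s_v\le\int_{B_R}m^{p-1}|\nabla^2v|\le\|m\|_p^{p/2}\Big(\int_{B_R}m^{p-2}|\nabla^2v|^2\Big)^{1/2}\le\|m\|_p^{p-1}\|\nabla^2u\|_p .
\end{equation}

To bound $\|m\|_p$, let $\eta$ equal $1$ for $r\le\sqrt R$ and $0$ for $r\ge R$, and be affine in $\log r$ in between. The radial function $V=\int_r^\infty\varrho\,\eta s\,d\varrho$ satisfies $\|\nabla^2V\|_p\le(1+2/\log R)\|m\|_p$. Also $r^2\bar f\in L^{p'}(\R^N)$, since $(N-2)p'>N$. Testing the equation with $s$ and using \eqref{eq:fU}, we get as $R\to\infty$
\[
 \|m\|_p^p=\int_{B_R}r^2\bar f\,s\le\int fV+o(1)\|m\|_p\le\big(\Krad\|f\|_{q'}+o(1)\big)\|m\|_p .
\]
So \eqref{eq:test} yields $\int fv\le\Krad\|f\|_{q'}\|\nabla^2u\|_p$. As $j\to\infty$, $f$ increases to $v^{q-1}$, and we obtain
\begin{equation}\label{eq:final}
 \|u\|_q\le\|v\|_q\le\Krad\|\nabla^2u\|_p .
\end{equation}
Thus $K_{N,p}\le\Krad$. The opposite inequality is trivial.
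\end{proof}

\subsection{The optimizers for $p\ge2$}
\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
Optimizers exist by (C), and each of them gives equality in \eqref{eq:final}. By Proposition~\ref{prop:sym} it is, up to sign and translation, a positive convex function of $|x|^2$. A suitable multiple $U$ solves the equation in \eqref{eq:PDE}. Then $\|\nabla^2U\|_p^p=\|U\|_q^q$, which gives the formula for $K_{N,p}$. The equation is invariant under $U\mapsto\lambda^kU(\lambda\,\cdot)$. It therefore remains to show that every positive solution $U\in\dot W^{2,p}$ which is convex in $|x|^2$ is bounded, and is determined by $U(0)$.

For such a solution, $s=-U'/r$ is positive and nonincreasing, and \eqref{eq:ode} and \eqref{eq:alpha} hold on $(0,\infty)$ with $f=U^{q-1}$. We have $n(\alpha+\beta)=-nm^{p-2}\dot s\ge-r(s^{p-1})'$. Integrating \eqref{eq:ode} and using \eqref{eq:alpha}, we find
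\begin{equation}\label{eq:sb}
 s(r)^{p-1}\le C(r_0)+r^2\bar f(r)+\int_r^{r_0}\varrho\bar f\,d\varrho,\qquad0<r<r_0 .
\end{equation}
Fix $b\in(0,k)$ with $(k-b)(q-1)<2$. Since $U\in L^q$ is decreasing, for each $\varepsilon>0$ there is $r_0$ such that $r^kU\le\varepsilon$ on $(0,r_0)$. For $\delta>0$ let $M=\sup_{(0,r_0)}r^kU/(r^b+\delta)<\infty$. Then
\[
 r^2f\le\varepsilon^{q-p}\big(M(r^b+\delta)r^{-k-2}\big)^{p-1}\quad\text{on }(0,r_0).
\]
Inserting this in \eqref{eq:sb} and integrating $-U'=rs$ gives $M\le C(r_0)+C\varepsilon^{(q-p)/(p-1)}M$. Both constants are independent of $\delta$, and $C$ depends only on $N,p,b$. We fix a small $\varepsilon$ and let $\delta\to0$, and obtain $U=O(r^{b-k})$. A second use of \eqref{eq:sb} shows that $s$ is bounded. Hence so is $U$.

We need the following comparison principle. Let $s_1,s_2$ be solutions of \eqref{eq:ode} on $(0,r_0)$ with finite energy, with data $\bar f_1\le\bar f_2$, and with $s_1(r_0)\le s_2(r_0)$. Then $s_1\le s_2$ on $(0,r_0)$. This follows by testing with $(s_1-s_2)_+$, since $m^p$ is strictly convex in $(a,s)$.

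Now let $U_1\ne U_2$ be two solutions with $U_1(0)=U_2(0)$. Let $r_*\in[0,\infty)$ be maximal such that $s_1=s_2$ on $(0,r_*)$. Suppose $s_1(r_0)=s_2(r_0)$ for some $r_0\in(r_*,r_*+1)$, and put $d=\sup_{(0,r_0)}|s_1-s_2|>0$. On $(0,r_0)$ we have $|U_1-U_2|\le C(r_0-r_*)d$, so both $\bar f_1/\bar f_2$ and $\bar f_2/\bar f_1$ are at most $1+C(r_0-r_*)d$. The homogeneity of \eqref{eq:ode}, the comparison principle and the boundedness of $s_1,s_2$ give $d\le C(r_0-r_*)d$, with $C$ independent of $r_0$. Thus $r_0$ cannot be close to $r_*$.

We may therefore assume that $s_1>s_2$ on a maximal interval $(r_*,r_1)$. Then $U_1\le U_2$ and $\bar f_1\le\bar f_2$ on $(0,r_1)$. If $r_1<\infty$, this contradicts the comparison principle. If $r_1=\infty$, then $U_1(0)=\int_0^\infty rs_1\,dr>\int_0^\infty rs_2\,dr=U_2(0)$, which is again a contradiction.
\end{proof}

\subsection{The value of $K_{N,1}$}\label{subsec:one}
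Let $0\ne u\in C_c^\infty(\R^N)$. Then $u^*$ is Lipschitz. Put $g=|\nabla u|$, $G=-(u^*)'$ and $P(r)=\SNO r^n$. Where $g>0$, let $H$ be the mean curvature of the level set of $u$, and set $gH=0$ elsewhere. With $\nu=\nabla u/g$ we have $\nabla g=(\nabla^2u)\nu$, and $\pm gH$ is the trace of $\nabla^2u$ on $\nu^\perp$. Hence, almost everywhere,
\begin{equation}\label{eq:pt}
 |\nabla g|^2+\frac{(gH)^2}n\le|\nabla^2u|^2,\qquad|\Delta u|\le|\nabla g|+g|H| .
\end{equation}
Choose increasing sets $E_r$ exhausting $\R^N$, with $|E_r|=|B_r|$ and $\{|u|>u^*(r)\}\subset E_r\subset\{|u|\ge u^*(r)\}$. The averages $\langle\cdot\rangle$ now refer to this family.

\begin{lemma}\label{lem:level}
For a.e.\ $r>0$,
\begin{gather}
 G\le\langle g\rangle,\qquad\frac{nG}r\le\langle g|H|\rangle,\qquad PG\le\int_{E_r}|\Delta u|,\label{eq:TL}\\
 P(r)G(r)+\int_{\{|x|>r\}}\frac{nG}{|x|}\le\int_{\R^N\setminus E_r}|\nabla g| .\label{eq:Nn}
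\end{gather}
\end{lemma}

\begin{proof}
Call $r$ regular if $u^*(r)$ is a positive regular value of $|u|$. By Sard's theorem, $G=0$ at almost every other $r$. It suffices to treat regular $r$; for \eqref{eq:Nn} at the other radii, pass to the infimum of the larger regular radii, if there are any. For regular $r$ we may take $E_r=\{|u|>u^*(r)\}$. Its boundary $\Sigma_r$ is smooth, and the coarea formula gives
\begin{equation}\label{eq:co}
 \int_{\Sigma_r}\frac1g=\frac PG,\qquad\langle X\rangle=\frac GP\int_{\Sigma_r}\frac Xg .
\end{equation}
The first two inequalities in \eqref{eq:TL} follow from the isoperimetric inequality $\Hn(\Sigma_r)\ge P$ and from (D).

Let $\ell(r)$ be the least $\lambda$ such that $\Hn(\Sigma_r\cap\{g\le\lambda\})\ge P(r)$, and put $\ell(r)=0$ if $r$ is not regular. Choose $\Sigma_r'$ of area $P(r)$ with $\Sigma_r\cap\{g<\ell(r)\}\subset\Sigma'_r\subset\Sigma_r\cap\{g\le\ell(r)\}$. By the Cauchy--Schwarz inequality and \eqref{eq:co},
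\begin{equation}\label{eq:cs}
 PG\le\int_{\Sigma_r'}g .
\end{equation}
Since $\int_{\Sigma_r}g\le\int_{E_r}|\Delta u|$ by the divergence theorem, \eqref{eq:TL} is proved.

Let $\rho(x)=\inf\{r:x\in E_r\}$. This function is equimeasurable with $|x|$. So the isoperimetric inequality implies that $\Hn(\partial S)\ge\int_Sn/\rho$ for every bounded open set $S$. We apply this to $S=E_{r'}\cup\{g>\lambda\}$, where $\lambda>0$, $r'\ge r$ and $\ell(r')>\lambda$. The boundary of $S$ is contained in the union of $\Sigma_{r'}\cap\{g\le\lambda\}$ and $\{g=\lambda\}\setminus E_r$. Since $\int_{E_{r'}}n/\rho=P(r')$, we get
\[
 \Hn(\{g=\lambda\}\setminus E_r)\ge\Hn(\Sigma'_{r'}\cap\{g>\lambda\})+\int_{\{\rho>r',\,g>\lambda\}}\frac n\rho .
\]
If $\ell(r)>\lambda$, take $r'=r$. Otherwise $\Sigma'_r\cap\{g>\lambda\}$ is empty, and we let $r'$ decrease to the infimum of its admissible values. In both cases, and trivially if there is no admissible $r'$,
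\[
 \Hn(\{g=\lambda\}\setminus E_r)\ge\Hn(\Sigma'_r\cap\{g>\lambda\})+\int_{\{\rho>r,\ \min(g,\ell(\rho))>\lambda\}}\frac n\rho .
\]
Integration in $\lambda$ gives
\[
 \int_{\R^N\setminus E_r}|\nabla g|\ge\int_{\Sigma'_r}g+\int_{\{|x|>r\}}\frac n{|x|}\,\big\langle\min(g,\ell(\rho))\big\rangle .
\]
By \eqref{eq:co} and the definition of $\ell$, the last average is at least $G$. Now \eqref{eq:Nn} follows from \eqref{eq:cs}.
\end{proof}

\begin{proof}[Proof of part (i) of Theorem~\ref{th:main} for $p=1$]
Here $k+1=n$. Put $r=e^t$ and
\[
 w(t)=r^nG,\qquad A(t)=r^N\langle|\nabla g|\rangle,\qquad B(t)=\frac{r^N}n\langle g|H|\rangle .
\]
Then $\|u\|_q^q=\SNO\int_\R(\T w)^q$. By \eqref{eq:pt} and Jensen's inequality, $\|\nabla^2u\|_1\ge\SNO\int_\R\sqrt{A^2+nB^2}$. Lemma~\ref{lem:level} and \eqref{eq:pt} give
\begin{equation}\label{eq:three}
 0\le w\le B,\qquad w\le\Gamma_-:=\int_{-\infty}^t(A+nB),\qquad w\le\Gamma_+:=\int_t^\infty(A-nw) .
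\end{equation}
The functions $w,A,B$ are $O(e^{Nt})$ and vanish for large $t$. Add $\varepsilon e^{-|t|}$ to $w$ and to $B$, and $N\varepsilon e^{-|t|}$ to $A$. This preserves \eqref{eq:three}. For the modified functions we shall find $W\in W^{1,1}(\R)$ with
\begin{equation}\label{eq:goal}
 \int_\R\sqrt{(nW-W')^2+nW^2}\le\int_\R\sqrt{A^2+nB^2},\qquad\|\T W\|_q\ge\|\T w\|_q .
\end{equation}
In view of \eqref{eq:Krad}, letting $\varepsilon\to0$ then gives $\|u\|_q\le K^{\rm rad}_{N,1}\|\nabla^2u\|_1$, and the theorem follows by density.

We have $\Gamma_-<\Gamma_+$ near $-\infty$ and $\Gamma_->\Gamma_+$ near $+\infty$, so the two functions agree at some $t_0$. Set $(\Gamma,D)=(\Gamma_-,B)$ for $t\le t_0$ and $(\Gamma,D)=(\Gamma_+,w)$ for $t>t_0$. Then
\[
 w\le D\le B,\qquad w\le\Gamma,\qquad|nD-\Gamma'|=A ,
\]
and each of $w,A,B,\Gamma$ lies between two positive multiples of $e^{-|t|}$. Hence
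\[
 \sigma(t)=\int_{t_0}^t\frac D\Gamma\qquad\text{and}\qquad\theta(t)=\int_{t_0}^t\frac w\Gamma
\]
are bi-Lipschitz homeomorphisms of $\R$. Define $W$ by $W(\sigma(t))=\Gamma(t)$. Then $W(\sigma)\sigma'=D$ and $W'(\sigma)\sigma'=\Gamma'$. So the first integral in \eqref{eq:goal} equals $\int\sqrt{A^2+nD^2}$, which proves the first inequality.

For $t\ge t_0$ we have $\theta=\sigma$. For $t\le t_0$ we have $\sigma\le\theta\le0$, and $W$ is increasing on $(-\infty,0]$. Therefore $W(\theta)\theta'\ge w$ a.e. Since also $\theta'\le1$,
\[
 (\T W)(\theta(t))=\int_t^\infty e^{-k(\theta(y)-\theta(t))}\,W(\theta(y))\,\theta'(y)\,dy\ge\T w(t) .
\]
Finally, the identity $k\T W-(\T W)'=W$ and its analogue for $w$ give
\[
 k\int_\R(\T W)^q=\int_\R(\T W)^{q-1}W=\int_\R\big((\T W)(\theta)\big)^{q-1}W(\theta)\,\theta'\ge\int_\R(\T w)^{q-1}w=k\int_\R(\T w)^q .
\]
This proves \eqref{eq:goal}.
\end{proof}

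\section{Proof of Theorem~\ref{th:lor}}
The constant in \eqref{eq:lor} is $k\sqrt{(k+1)^2+n}$. By density and Fatou's lemma we may assume $0\ne u\in C_c^\infty(\R^N)$.

Let $p\ge2$. Take $v$ from Proposition~\ref{prop:sym}, and put $s=-v'/r$ and $a=v''$. Integration by parts gives $\int s^{p-1}a=(k+1)\int s^p$. Hence $\int s^{p-2}a^2\ge(k+1)^2\int s^p$ by the Cauchy--Schwarz inequality. Since $s$ is nonincreasing, \eqref{eq:sym} and \eqref{eq:prec} give
\[
 \big((k+1)^2+n\big)\|s\|_p^p\le\int s^{p-2}|\nabla^2v|^2\le\|s\|_p^{p-2}\|\nabla^2u\|_p^2 .
\]
By \eqref{eq:hardy}, $\|s\|_p\ge k\|v/r^2\|_p$. By \eqref{eq:prec} with $\zeta=(u^*)^{p-1}r^{-2p}$ and H\"older's inequality, $\|v/r^2\|_p\ge\|u^*/r^2\|_p$. This proves \eqref{eq:lor}.

Let $1<p<2$. We use the notation of Section~\ref{subsec:one}. By \eqref{eq:TL} and Jensen's inequality, $\|gH\|_p\ge n\|G/r\|_p$ and $G^p\le\langle g^p\rangle\prec(g^*)^p$. The P\'olya--Szeg\H{o} inequality, the first order Hardy inequality and \eqref{eq:prec} now give
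\[
 \|\nabla g\|_p\ge(k+1)\|g^*/r\|_p\ge(k+1)\|G/r\|_p .
\]
By \eqref{eq:pt} and the reverse Minkowski inequality in $L^{p/2}$,
\[
 \|\nabla^2u\|_p^2\ge\|\nabla g\|_p^2+\frac1n\|gH\|_p^2\ge\big((k+1)^2+n\big)\|G/r\|_p^2 ,
\]
and \eqref{eq:lor} follows from \eqref{eq:hardy}.

To see that the constant is optimal, fix $0\le\eta\in C_c^\infty(\R)$, $\eta\ne0$, and take the radial function corresponding to $w(t)=\eta(\varepsilon t)$. It is nonincreasing. As $\varepsilon\to0$ we have $\|w'\|_p/\|w\|_p\to0$ and $k\|\T w\|_p/\|w\|_p\to1$, so the ratio of the two sides of \eqref{eq:lor} tends to $1$. \qed

\end{document}
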